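\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{mainteo}{Theorem}
\renewcommand{\themainteo}{\Alph{mainteo}}
\newtheorem{maincoro}[mainteo]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sys}{\mathrm{Sys}_2}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\res}{\mathbin{\llcorner}}

\title{Systolic Freedom in K\"ahler Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that K\"ahler metrics satisfy no isosystolic inequality for integral $2$-cycles. In every complex dimension $n\geq 2$ there is a projective manifold carrying K\"ahler metrics of volume one with arbitrarily large $2$-systole. Among K\"ahler surfaces whose second homology is detected by holomorphic $1$-forms, this happens exactly when the irregularity is at least three. Examples include surfaces of general type, and locally symmetric metrics on a product of two curves. On $\mathbb{C}P^n$, $n\geq2$, where all K\"ahler metrics have the same normalized systole, we show that conformally K\"ahler metrics are already systolically free.
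\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic problem in systolic geometry, going back to M.~Berger \cite{Berger}, is to decide when the volume of a closed manifold controls the size of its smallest non-trivial cycle. The \emph{$2$-systole} $\Sys(g)$ of a metric $g$ is the infimum of the areas of the integral $2$-cycles that are not homologous to zero. In real dimension $2n$, one asks for an inequality
\begin{equation}\label{ineq}
\Sys(g)^n\leq C\,\Vol(g),
\end{equation}
with $C$ independent of $g$. A class of metrics on a fixed manifold for which no such constant exists is called \emph{systolically free}.

The positive results on this problem are modeled on K\"ahler geometry. On every manifold that admits a K\"ahler structure, M.~Gromov proved \eqref{ineq} for the \emph{stable} systole, in which integral classes may be represented by real cycles (\cite{Gromov83}, see also \cite{BangertKatz}). Using pseudo-holomorphic curves, he obtained the sharp integral inequality near the Fubini--Study metric of $\C P^2$ \cite[\S0.2.B]{Gromov85}. For arbitrary Riemannian metrics, however, \eqref{ineq} is false. After the first examples of freedom \cite{Gromov96,Pittet,BabenkoKatz}, M.~Katz and A.~Suciu showed that it fails on every closed orientable $4$-manifold \cite{KS99}, and also on $\C P^n$ for all $n\geq2$ \cite{KS01}. Their metrics come from surgery and from pull-backs of metrics on polyhedra, and bear no relation to a complex structure.

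It is therefore natural to ask whether compatibility with a complex structure restores the inequality. In a K\"ahler manifold, positive holomorphic chains minimize area, and their area is determined by cohomology. In particular, all K\"ahler metrics on $\C P^n$ satisfy $\Sys^n=n!\,\Vol$. L.~L.~Junior \cite{Junior} recently compared the systole with the least area of a holomorphic chain for Hermitian metrics near the Fubini--Study metric. Sharp bounds for the $2$-systole of K\"ahler metrics of positive scalar curvature were found by Z.~Sha \cite{Sha} and R.~Tsiamis \cite{Tsiamis}. To our knowledge, no systolically free family of K\"ahler metrics was known for \eqref{ineq}. We construct such families.

Let $X$ be a compact connected K\"ahler surface of irregularity $q=\dim H^0(X,\Omega^1_X)$. Each holomorphic $1$-form $\alpha$ defines a closed semi-positive form $\omega_\alpha\doteq\frac i2\,\alpha\wedge\bar\alpha$. We say that $X$ is \emph{separated by one-forms} if
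\begin{equation}\label{sep}
\text{for every non-zero $A\in H_2(X,\Z)$ there is $\alpha\in H^0(X,\Omega^1_X)$ with }\int_A\omega_\alpha\neq0 .
\end{equation}
This forces $q\geq2$. Our main result settles the problem for all such surfaces.

\begin{mainteo}\label{thmA}
Let $X$ be a compact K\"ahler surface separated by one-forms.
\begin{enumerate}[label=\alph*)]
\item If $q=2$, there is a constant $C$ such that every K\"ahler metric on $X$ satisfies $\Sys^2\leq C\,\Vol$.
\item If $q\geq3$, then for every $L>0$ there is a K\"ahler metric $g$ on $X$ with
$$\Vol(g)=1\qquad\text{and}\qquad\Sys(g)\geq L.$$
\end{enumerate}
\end{mainteo}

The complex structure is fixed throughout, and the lower bound holds for all homologically non-trivial integral cycles, holomorphic or not. By Gromov's stable inequality, the ratio between the systole and the stable systole of these metrics is unbounded.

Our first application concerns products of curves. We write $\overline C$ for the curve $C$ with the conjugate complex structure.

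\begin{maincoro}\label{corB}
Let $C_1,C_2$ be compact Riemann surfaces. If one of them is rational, or both are elliptic, then the K\"ahler metrics on $C_1\times C_2$ satisfy \eqref{ineq}. In all other cases they are systolically free, provided that $\mathrm{Hom}(\mathrm{Jac}\,C_1,\mathrm{Jac}\,\overline{C_2})=0$.
\end{maincoro}

The last condition holds for a very general pair of curves of any given genera, so we obtain surfaces of general type. It also holds when $C_1$ has genus at least two and a simple Jacobian, as does the curve $y^2=x^5-1$, and $C_2$ is any elliptic curve. In that case the metrics can be taken locally symmetric.

\begin{maincoro}\label{corC}
Let $C$ be a curve of genus at least two with simple Jacobian, and let $E$ be an elliptic curve.
\begin{enumerate}[label=\alph*)]
\item The K\"ahler metrics on $C\times E$ that are locally isometric to $\mathbb H^2\times\R^2$ are systolically free. In particular, \eqref{ineq} fails for K\"ahler metrics of constant scalar curvature and non-positive sectional curvature.
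\item For every $n\geq2$, the K\"ahler metrics on $C\times E\times\C P^{n-2}$ are systolically free.
\end{enumerate}
\end{maincoro}

The metrics in Theorem~\ref{thmA} are explicit. We fix any K\"ahler metric $h$ and set
\begin{equation}\label{metrics}
g_{\alpha,R}\doteq h+R^2|\alpha|^2,\qquad R\geq1,
\end{equation}
whose K\"ahler form is $\omega_h+R^2\omega_\alpha$. On $C\times E$ this is a holomorphic analogue of the shear in Gromov's example on $S^1\times S^3$ \cite{Gromov96}. The volume has order $R^2$, so we must exclude non-trivial cycles of area $O(R)$. Such a cycle is almost tangent to the foliation $\alpha=0$. For generic $\alpha$, this confines its homology class to a box with one side of order $R$, one side of order $1/R$, and the remaining sides bounded. If the implied constants are large, this box contains non-zero lattice points by Minkowski's theorem, in agreement with the stable inequality. The key step is to show that, for \emph{integral} cycles and $q\geq3$, the long side shrinks from $R$ to $R^{7/8}$. The volume of the box then tends to zero, and the non-divergence theorem of D.~Kleinbock and G.~Margulis \cite{KM} shows that for most $\alpha$ it contains no non-zero lattice point.

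Finally, we return to the complex projective space, where a conformal factor is enough to destroy the inequality.

\begin{mainteo}\label{thmD}
For every $n\geq2$, the conformally K\"ahler metrics on $\C P^n$, with its standard complex structure, are systolically free.
\end{mainteo}

In particular, Gromov's local inequality does not extend to all Hermitian metrics, whatever the constant. Theorem~E of \cite{Junior} states that a Gauduchon metric near the Fubini--Study metric maximizes the normalized holomorphic systole in its conformal class. On $\C P^2$, Theorem~\ref{thmD} shows that far from the Fubini--Study metric this fails by an arbitrarily large factor, even for K\"ahler metrics.

We leave two questions open. Our proof of Theorem~\ref{thmA} gives no rate of divergence. It also depends on holomorphic $1$-forms, and we do not know whether the K\"ahler metrics on a simply connected manifold can be systolically free.

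\subsection*{Organization of the paper}
Section~\ref{sec:fol} studies the periods and the leaves of a generic holomorphic $1$-form. In Section~\ref{sec:cycles} we estimate the homology class of an integral cycle that is almost tangent to the leaves. Theorem~\ref{thmA} is proved in Section~\ref{sec:main}. Section~\ref{sec:app} contains the proofs of Corollaries~\ref{corB} and~\ref{corC}, and the independent proof of Theorem~\ref{thmD}.

\section{The Foliation of a Generic One-Form}\label{sec:fol}

The purpose of this section is to show that, for almost every $\alpha$, the transverse geometry of the foliation $\alpha=0$ is that of a Diophantine group of translations of the plane. We first fix notation.

\subsection*{Preliminaries}
An \emph{integral cycle} is a closed integral current \cite{Federer}, and its area is its mass. A Lipschitz cycle defines an integral current of no larger mass, and our upper bounds are attained by smooth surfaces. Hence our results hold for either definition of the systole.

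Let $X$ be separated by one-forms, with a fixed K\"ahler metric $h$. Put $V=H^0(X,\Omega^1_X)$, and view $\Gamma=H_1(X,\Z)/\mathrm{torsion}$ as a lattice in $V^*$. Let $\pi:\tilde X\to X$ be the covering with group $\Gamma$, and let $\Psi:\tilde X\to V^*$ be the lift of the Albanese map. It is proper and $\Gamma$-equivariant.

A compact curve in $X$ is homologically non-trivial, so by \eqref{sep} it is not contracted by the Albanese map. This map is therefore finite. In particular $q\geq2$, and there are $\alpha,\alpha'\in V$ with $\alpha\wedge\alpha'\neq0$.

We identify $H\doteq H_2(X,\R)$ with $H^2(X,\R)$, denote the intersection form by a dot, and write $e_\alpha\doteq[\omega_\alpha]$. Thus $e_\alpha\cdot e_\alpha=0$, while $e_\alpha\cdot e_{\alpha'}>0$ if $\alpha\wedge\alpha'\neq0$. By \eqref{sep}, the group $H_2(X,\Z)$ has no torsion. We identify it with $\Z^b\subset\R^b=H$ and use the Euclidean norm on $H$.

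Until the end of the proof of Theorem~\ref{thm:measure} we assume $q\geq3$, and we set
$$m\doteq2q-2\geq4,\qquad a\doteq\frac{m+1}{2}.$$
For $\alpha\in V$, the \emph{period} of $\gamma\in\Gamma$ is $p(\gamma)\doteq\int_\gamma\alpha$.

\begin{defi}
A form $\alpha\in V$ is \emph{generic} if its zero set $Z$ is finite and there is $c>0$ such that $|p(\gamma)|\geq c|\gamma|^{-a}$ for all $\gamma\in\Gamma\setminus\{0\}$.
\end{defi}

\begin{lema}\label{lem:generic}
Almost every $\alpha\in V$ is generic.
\end{lema}
\begin{proof}
Since the Albanese map is finite, the locus where its differential has rank $k$ has dimension at most $k$. Hence the analytic set $\{(x,\alpha):\alpha(x)=0\}\subset X\times V$ has dimension at most $q$. Its fiber over almost every $\alpha$ is then zero-dimensional, and so finite.

Inside a fixed ball of $V$, the set where $|p(\gamma)|<|\gamma|^{-a}$ has measure $O(|\gamma|^{-2a-2})=O(|\gamma|^{-2q-1})$. This is summable over $\Gamma\setminus\{0\}$, and each set $\{p(\gamma)=0\}$ is null. We conclude by the Borel--Cantelli lemma.
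\end{proof}

In the rest of this section and in Section~\ref{sec:cycles}, a generic $\alpha$ is fixed. The positive constants $c$ and $C$ may depend on it, and may change from line to line.

\subsection*{The periods}
The periods span $\C$ over $\R$, since otherwise the real part of a non-zero multiple of $\alpha$ would be exact. A \emph{frame} is a linearly independent family $\gamma_1,\dots,\gamma_{m+2}\in\Gamma$ such that $p(\gamma_{m+1})$ and $p(\gamma_{m+2})$ generate a lattice $\Lambda\subset\C$. Given a frame, we write $\mathbb T=\C/\Lambda$, $\tau_i=p(\gamma_i)$, and $\mathbf n\cdot\tau=\sum_{i\leq m}n_i\tau_i$ for $\mathbf n\in\Z^m$. We also put $I_\ell=\{0,\dots,\ell-1\}^m$.

\begin{lema}\label{lem:periods}
The following properties hold.
\begin{enumerate}[label=\alph*)]
\item For every frame there is $c>0$ such that, for all $\ell\geq1$, the points $\mathbf n\cdot\tau$ with $\mathbf n\in I_\ell$ are at mutual distance at least $c\ell^{-a}$ in $\mathbb T$.
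\item The group $p(\Gamma)$ is dense in $\C$. Every $u\in C_c^\infty(\C)$ with $\int u=0$ is a finite sum of functions $v(\cdot+s)-v$, with $v\in C^\infty_c(\C)$ and $s\in p(\Gamma)$.
\end{enumerate}
\end{lema}
\begin{proof}
The distance between two of the points in a) equals $|p(\gamma)|$ for some $\gamma\neq0$ with $|\gamma|\leq C\ell$. This proves a).

Let $k\neq0$ belong to the dual lattice of $\Lambda$, and put $\varepsilon(k)=\max_{i\leq m}\mathrm{dist}(k(\tau_i),\Z)$. By a), the points $\mathbf n\cdot\tau$ with $\mathbf n\in I_\ell$ are the centers of disjoint discs of radius $\sigma=c\ell^{-a}$. Their total area is at least $c/\ell$, and they lie in the set where $\mathrm{dist}(k(x),\Z)\leq m\ell\varepsilon(k)+|k|\sigma$. Since $a\geq2$, comparing areas gives
$$\ell^{-1}\leq C\big(\ell\,\varepsilon(k)+|k|\,\ell^{-2}\big).$$
Taking $\ell=\lceil2C|k|\rceil$, we obtain $\varepsilon(k)\geq c|k|^{-2}$. Density follows from Kronecker's theorem. Moreover, every smooth function of mean zero on $\mathbb T$ has the form $\sum_i\big(w_i(\cdot+\tau_i)-w_i\big)$ with $w_i$ smooth. To see this, assign each pair of frequencies $\pm k$ to an index $i$ attaining $\varepsilon(k)$, and divide the Fourier coefficient at $k$ by $e^{2\pi\sqrt{-1}\,k(\tau_i)}-1$.

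To return to the plane, let $\Pi u=\sum_{l\in\Lambda}u(\cdot+l)$, and choose $\chi\in C^\infty_c(\C)$ with $\Pi\chi=1$. Apply the above to $\Pi u$, and subtract from $u$ the differences associated with $v_i=\chi w_i$. This reduces b) to the case $\Pi u=0$. In that case
$$u=u-\chi\,\Pi u=\sum_{l\in\Lambda}\big(\chi(\cdot-l)\,u-\chi\,u(\cdot+l)\big),$$
which is a finite sum of the required form.
\end{proof}

\subsection*{The leaves}
Let $f=f_1+if_2:\tilde X\to\C$ be the primitive of $\pi^*\alpha$ given by $f(x)=\Psi(x)(\alpha)$. It satisfies $f(\gamma x)=f(x)+p(\gamma)$. Its restriction to $Y\doteq\tilde X\setminus\pi^{-1}(Z)$ is a submersion. The connectedness of the fibers $F_w=f^{-1}(w)$ is a case of C.~Simpson's Lefschetz theorem \cite{Simpson}. We need them to remain connected after the critical points are removed, and we give a direct proof of both facts.

\begin{prop}\label{prop:leaves}
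The map $f:Y\to\C$ is surjective and has connected fibers.
\end{prop}
\begin{proof}
Every point of $\tilde X$ has arbitrarily small neighborhoods in which all fibers of $f$ are path-connected. At a critical point, this is the connectedness of the Milnor fiber of an isolated plane curve singularity, together with the cone structure of the singular fiber \cite{Milnor}. Since $X$ is compact and $f$ is open, there are $\delta,r>0$ with the following two properties, for every $x\in\tilde X$. The ball $B(x,2\delta)$ lies in such a neighborhood of diameter at most one, and $f(B(x,\delta))$ contains the disc $D(f(x),r)$. In particular, $f(\tilde X)=\C$. Subdividing a path into steps shorter than $\delta$, we also obtain:
\begin{itemize}
\item[$(*)$] If $x,y$ are joined by a path in $F_w$ and $|w'-w|<r$, then any points $x'\in B(x,\delta)\cap F_{w'}$ and $y'\in B(y,\delta)\cap F_{w'}$ are joined in $F_{w'}$ within distance one of that path.
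\end{itemize}

For $|w-w'|<r$, property $(*)$ defines a map $t_{w'w}:\pi_0(F_w)\to\pi_0(F_{w'})$. We have $t_{ww}=\mathrm{id}$. By the choice of $\delta$, we also have $t_{w''w'}t_{w'w}=t_{w''w}$ whenever all three maps are defined. Hence the sets $\pi_0(F_w)$ form a covering space of $\C$. It is a continuous image of $\tilde X$, so it is connected and has one sheet. Thus every $F_w$ is connected. We record two uniform consequences.
\begin{enumerate}[label=(\roman*)]
\item For each $D$ there is $D'$ such that any two points of a fiber at distance at most $D$ are joined in that fiber by a path of diameter at most $D'$. Indeed, the set of such pairs is compact modulo $\Gamma$, and $(*)$ gives a locally uniform bound.
\item There is $D_0$ such that for every $\xi\in V^*$ some $x\in F_{\xi(\alpha)}$ satisfies $|\Psi(x)-\xi|\leq D_0$. Indeed, by equivariance we may restrict $\xi$ to a compact set. Every compact subset of $\C$ lies in the image of a compact set, because $f$ is open and surjective.
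\end{enumerate}

Now fix $w$. Since $Z$ is finite and $p$ is injective, $F_w$ contains finitely many critical points. The affine hyperplane $\{\xi\in V^*:\xi(\alpha)=w\}$ has real dimension $m\geq2$, so the complement of a ball in it is connected. Given two points of $F_w$ outside a large compact set, join their images under $\Psi$ by a chain in this hyperplane that has steps of length at most one and avoids a large ball. By (ii), and since $\Psi$ is a quasi-isometry, this chain lifts up to bounded error to a chain in $F_w$ with bounded steps. By (i), the two points are then joined in $F_w\cap Y$.

Thus one component of $F_w\cap Y$ contains all points of $F_w$ outside a compact set. The closure of any other component would be a compact complex curve. The map $\Psi$ would be constant on it, contradicting the finiteness of the Albanese map.
\end{proof}

For a compactly supported $2$-form $\theta\in\Omega^2_c(Y)$, let $f_*\theta\in C_c^\infty(\C)$ be its integral along the fibers. Then
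\begin{equation}\label{push}
f_*(\gamma^*\theta)=(f_*\theta)(\cdot+p(\gamma)),\qquad\int_\C f_*\theta=\int_Y\theta\wedge\pi^*\omega_\alpha .
\end{equation}
A \emph{box} is an open set $U\subset Y$ with holomorphic coordinates $(f,\pr):U\to\Delta\times B$, where $\Delta$ is a disc and $B$ is the unit disc. Fix a non-negative form $\beta\in\Omega^2_c(B)$ of integral one. For $\varphi\in C^\infty_c(\Delta)$, the form $\theta_U[\varphi]\doteq(\varphi\circ f)\,\pr^*\beta$ has fiber integral $\varphi$. The next lemma is a special case of A.~Haefliger's description of integration along leaves \cite{Haefliger}.

\begin{lema}\label{lem:poincare}
The map $f_*:\Omega^2_c(Y)\to C^\infty_c(\C)$ is surjective. If $f_*\theta=0$, then
$$\theta=d\eta+df_1\wedge\eta_1+df_2\wedge\eta_2,\qquad\text{with }\eta,\eta_1,\eta_2\in\Omega^1_c(Y).$$
\end{lema}
\begin{proof}
Surjectivity follows from a partition of unity on $\C$. Write $\equiv$ for equality modulo forms of the displayed type. The compactly supported Poincar\'e lemma with parameters gives $\theta\equiv\theta_U[f_*\theta]$ for $\theta\in\Omega^2_c(U)$. If two boxes $U,U'$ share a point over $w$, comparison with a smaller box shows that $\theta_U[\varphi]\equiv\theta_{U'}[\varphi]$ for all $\varphi$ supported near $w$. By Proposition~\ref{prop:leaves}, the same holds for any two boxes that meet $F_w$.

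If $f_*\theta=0$, a partition of unity on $Y$ gives $\theta\equiv\sum_j\theta_{U_j}[\varphi_j]$, a finite sum with $\sum_j\varphi_j=0$. Decompose the $\varphi_j$ using a sufficiently fine partition of unity on $\C$. For each element of this partition, the corresponding terms can be moved to a single box, where they cancel.
\end{proof}

\section{Cycles Almost Tangent to the Leaves}\label{sec:cycles}

We now turn to integral cycles. Let $\M(T)$ be the mass of a current $T$ with respect to $h$. The \emph{transverse mass} of a $2$-cycle is
$$\N_\alpha(T)\doteq\M(T\res\mathrm{Re}\,\alpha)+\M(T\res\mathrm{Im}\,\alpha).$$
It vanishes when $T$ is tangent to the leaves. This section is devoted to the following estimate.

\begin{teo}\label{thm:estimate}
Let $\alpha$ be generic. There is $C>0$ such that for every integral $2$-cycle $T$ in $X$ there exists $\lambda\in\R$ with
\begin{equation}\label{estimate}
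\big|[T]-\lambda e_\alpha\big|\leq C\,\N_\alpha(T),\qquad|\lambda|\leq C\big(1+\N_\alpha(T)\big)\big(1+\M(T)\big)^{7/8}.
\end{equation}
\end{teo}

The statement is false for real cycles, as large multiples of the current $\omega_\alpha$ show.

We first make some choices that do not depend on $T$. Fix a box $U\cong\Delta\times B$ on which $\pi$ is injective and $\pr$ is Lipschitz. Choosing the base point of $\Psi$ at its center, we may assume that $\Delta=D(0,r_0)$. Since the periods are dense, there is a frame whose lattice $\Lambda$ has a fundamental parallelogram $P\subset D(0,r_0/50)$. Fix a function $v_0$ that is smooth, compactly supported in the interior of $P$, and of integral one.

Given $T$, let $\tilde T$ be its $\Gamma$-invariant lift to $\tilde X$, and put
$$N\doteq\N_\alpha(T),\qquad\mu\doteq1+\M(T),\qquad\lambda\doteq\tilde T\big(\theta_U[v_0]\big).$$
No constant below depends on $T$.

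\subsection*{The direction of the homology class}
Suppose that $\theta\in\Omega^2_c(Y)$ satisfies $f_*\theta=0$, and let $\varphi\in C^\infty(\C)$. By Lemma~\ref{lem:poincare}, the form $(\varphi\circ f)\theta$ differs from $d\big((\varphi\circ f)\eta\big)$ by terms divisible by $df_1$ or $df_2$. Since $\tilde T$ is closed,
\begin{equation}\label{basic}
\big|\tilde T\big((\varphi\circ f)\,\theta\big)\big|\leq C_\theta\,N\,\|\varphi\|_{C^1}.
\end{equation}

\begin{lema}\label{lem:direction}
We have $|[T]-\lambda e_\alpha|\leq CN$.
\end{lema}
\begin{proof}
It suffices to test against finitely many cohomology classes. Since $Z$ is finite, each class has a representative $\Theta$ that vanishes near $Z$. By a partition of unity, $\Theta=\pi_*\theta$ for some $\theta\in\Omega^2_c(Y)$. Put $\theta'=\theta-([\Theta]\cdot e_\alpha)\,\theta_U[v_0]$. Then
$$\tilde T(\theta')=[\Theta]\cdot\big([T]-\lambda e_\alpha\big),$$
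and $f_*\theta'$ has integral zero by \eqref{push}. By Lemma~\ref{lem:periods} and the surjectivity of $f_*$, there are finitely many $\theta_j\in\Omega^2_c(Y)$ and $\gamma'_j\in\Gamma$ such that
$$\theta''=\theta'-\sum_j\big((\gamma'_j)^*\theta_j-\theta_j\big)$$
has zero fiber integral. The invariance of $\tilde T$ gives $\tilde T(\theta')=\tilde T(\theta'')$. We conclude by \eqref{basic} with $\varphi=1$.
\end{proof}

\subsection*{The length of the homology class}
Integrality enters through the slices of $T$ by transversal discs. For almost every $y\in B$, the measure
$$z_y\doteq f_*\langle\tilde T\res U,\pr,y\rangle$$
on $\Delta$ is a finite integer combination of Dirac masses \cite[\S4.3]{Federer}. We regard $\beta$ as a probability measure and put $\bar z=\int z_y\,\beta(y)$. The slicing formulas give
\begin{equation}\label{slices}
\int_B\M(z_y)\,\beta(y)\leq C_0\,\mu,\qquad\langle\bar z,\varphi\rangle=\tilde T\big(\theta_U[\varphi]\big).
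\end{equation}
In particular, $\lambda=\langle\bar z,v_0\rangle$. For $0<\sigma\leq r_0/50$ and $x\in P$, we count points with sign in the open disc of radius $\sigma$:
$$G_y(x)\doteq z_y\big(D(x,\sigma)\big),\qquad G(x)\doteq\bar z\big(D(x,\sigma)\big).$$
Identifying $P$ with $\mathbb T$, we view $G_y$ and $G$ as functions on $\mathbb T$.

\begin{lema}\label{lem:invariance}
There is $C$, independent of $\sigma$, such that
$$\int_B\|G_y-G\|_{L^1(\mathbb T)}\,\beta(y)\leq C\sigma N,\qquad\|G(\cdot+\tau_i)-G\|_{L^1(\mathbb T)}\leq C\sigma N\quad(1\leq i\leq m).$$
\end{lema}
\begin{proof}
The first bound is a form of the bounded variation estimate for slices (cf.\ \cite{AK}). Let $\nu$ be the sum of the variation measures of $\tilde T\res df_1$ and $\tilde T\res df_2$ on $U$, so that $\nu(U)\leq N$. For $\varphi\in C_c^\infty(\Delta)$ and $\zeta\in\Omega^1_c(B)$, the closedness of $\tilde T$ gives
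$$\int_B\langle z_y,\varphi\rangle\,d\zeta(y)=-\tilde T\big(d(\varphi\circ f)\wedge\pr^*\zeta\big).$$
Hence the function $y\mapsto\langle z_y,\varphi\rangle$ has total variation at most $C\int_U|d\varphi|\circ f\,d\nu$. By the Poincar\'e inequality on $B$,
$$\int_B|\langle z_y-\bar z,\varphi\rangle|\,\beta(y)\leq C\int_U|d\varphi|\circ f\,d\nu .$$
Take smooth functions $\varphi_j\geq0$ increasing to the indicator of $D(0,\sigma)$, with $\int|d\varphi_j|\leq2\pi\sigma$. Apply the inequality to $\varphi_j(\cdot-x)$ and integrate over $x\in P$. The first bound follows from the theorems of Fubini and Fatou.

For $x\in P$, the representative of $x+\tau_i$ in $P$ is $x+s$, where $s$ belongs to the finite set of periods $(\tau_i+\Lambda)\cap(P-P)$. Fix such an $s=p(\gamma)$. Choose $\chi\in C_c^\infty(D(0,r_0/2))$ equal to one on $D(0,r_0/4)$. The form
$$\theta=\gamma^*\theta_U[\chi(\cdot-s)]-\theta_U[\chi]$$
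has zero fiber integral. For $\varphi$ supported in $D(0,r_0/4)$, estimate \eqref{basic} and the invariance of $\tilde T$ yield
$$\big|\langle\bar z,\varphi(\cdot-s)\rangle-\langle\bar z,\varphi\rangle\big|\leq CN\|\varphi\|_{C^1}.$$
Let $\psi$ be smooth and supported in the interior of $P$, with $|\psi|\leq1$. The convolution $\varphi=\psi*\mathbf 1_{D(0,\sigma)}$ satisfies $\|\varphi\|_{C^1}\leq C\sigma$. Taking the supremum over $\psi$, we get
$$\int_P\big|\bar z(D(x+s,\sigma))-\bar z(D(x,\sigma))\big|\,dx\leq C\sigma N.$$
Summing over $s$ proves the second bound.
\end{proof}

Thus $G_y$ is almost invariant under $m$ independent translations. On the other hand, it vanishes along most of each long piece of orbit, because $z_y$ has few atoms. We combine these facts by the averaging argument of Coulhon and Saloff-Coste \cite{CSC}.

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
By Lemma~\ref{lem:direction}, it remains to bound $\lambda$. Let $\ell$ be the least positive integer with $\ell^m\geq6C_0\mu$. Let $\sigma=c\ell^{-a}$, where $c$ is a fixed constant, so small that $\sigma\leq r_0/50$ and the points in Lemma~\ref{lem:periods}~a) are $2\sigma$-separated. By \eqref{slices}, Lemma~\ref{lem:invariance} and Markov's inequality, there is an integral slice $z_y$ with
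$$\M(z_y)\leq3C_0\mu\leq\ell^m/2,\qquad\|G_y-G\|_{L^1}\leq C\sigma N.$$
Since its multiplicities are integers, $z_y$ has at most $\ell^m/2$ atoms.

For each $x\in\mathbb T$, consider the representatives in $P$ of the $\ell^m$ points $x+\mathbf n\cdot\tau$, $\mathbf n\in I_\ell$. The discs of radius $\sigma$ around them are disjoint. Hence $G_y(x+\mathbf n\cdot\tau)=0$ for at least half of the $\mathbf n\in I_\ell$, and therefore
$$|G_y(x)|\leq\frac2{\ell^m}\sum_{\mathbf n\in I_\ell}\big|G_y(x)-G_y(x+\mathbf n\cdot\tau)\big|.$$
By Lemma~\ref{lem:invariance}, each summand has $L^1$-norm at most $2\|G_y-G\|_{L^1}+Cm\ell\sigma N$. It follows that $\|G_y\|_{L^1}\leq C\ell\sigma N$, and then that $\|G\|_{L^1}\leq C\ell\sigma N$.

Finally, $v_0*\mathbf 1_{D(0,\sigma)}=\pi\sigma^2v_0+O(\sigma^3)$ uniformly, and $\M(\bar z)\leq C_0\mu$. Thus
$$\int_Pv_0\,G=\big\langle\bar z,v_0*\mathbf 1_{D(0,\sigma)}\big\rangle=\pi\sigma^2\lambda+O(\sigma^3\mu).$$
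Since $\ell$ is comparable to $\mu^{1/m}$, we conclude that
$$|\lambda|\leq C\Big(\frac{\ell N}{\sigma}+\sigma\mu\Big)\leq C\Big(N\mu^{\frac12+\frac3{2m}}+\mu^{\frac12}\Big).$$
As $m\geq4$, both exponents are at most $7/8$.
\end{proof}

\section{Systolic Freedom and Isosystolic Inequalities}\label{sec:main}

With Theorem~\ref{thm:estimate} in hand, the case $q\geq3$ of Theorem~\ref{thmA} becomes a problem in the geometry of numbers. We solve it first, and then treat the case $q=2$.

\subsection*{Lattice points in thin boxes}
We use the following polynomial case of the quantitative non-divergence theorem. An \emph{integral $k$-vector} is a non-zero product $A_1\wedge\dots\wedge A_k$ with $A_j\in\Z^b$. The Lebesgue measure of a set is denoted by $|\cdot|$.

\begin{teo}[{\cite[Theorem 5.2 and Proposition 3.4]{KM}}]\label{thm:KM}
Given positive integers $b,d,D$, there are $C,\vartheta>0$ with the following property. Let $\mathcal B\subset\R^d$ be a ball, and let $\Phi$ be a $b\times b$ matrix of real polynomials of degree at most $D$, invertible on the concentric ball $3^b\mathcal B$. Let $0<\rho\leq1/b$, and suppose that $\sup_{x\in\mathcal B}|\Phi(x)w|\geq\rho$ for every integral $k$-vector $w$, $1\leq k\leq b$. Then, for every $\varepsilon>0$,
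$$\big|\{x\in\mathcal B:\ |\Phi(x)A|<\varepsilon\text{ for some }A\in\Z^b\setminus\{0\}\}\big|\leq C(\varepsilon/\rho)^\vartheta\,|\mathcal B|.$$
\end{teo}

Fix a ball $\mathcal B\subset V$ such that $3^b\mathcal B$ does not contain the origin.

\begin{prop}\label{prop:lattice}
Fix $K\geq1$. Let $\mathcal E_R(K)$ be the set of $\alpha\in\mathcal B$ for which there are $A\in H_2(X,\Z)\setminus\{0\}$ and $\lambda\in\R$ with
\begin{equation}\label{box}
|A-\lambda e_\alpha|\leq K,\qquad|\lambda|\leq KR^{7/8},\qquad|A\cdot e_\alpha|\leq K/R.
\end{equation}
Then $|\mathcal E_R(K)|\to0$ as $R\to\infty$.
\end{prop}
\begin{proof}
In this proof, constants depend only on $X$, $h$ and $\mathcal B$. Let $\kappa=[\omega_h]$. Since $e_\alpha\cdot e_\alpha=0$ and $e_\alpha\cdot\kappa>0$ for $\alpha\neq0$, there is a splitting
$$H=\R e_\alpha\oplus H_\alpha\oplus\R\kappa,\qquad H_\alpha=\{A:A\cdot e_\alpha=A\cdot\kappa=0\}.$$
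For $0<t\leq1\leq R$, let $\Phi_{t,R}(\alpha)$ act on the three summands by the scalars
$$t^{1-b}R^{-1},\qquad t,\qquad tR,$$
respectively. The projections of the splitting have common denominator $(e_\alpha\cdot\kappa)^2$. The matrix $(e_\alpha\cdot\kappa)^2\,\Phi_{t,R}(\alpha)$ is polynomial of degree at most four in the real coordinates of $\alpha$. The scalar factor is bounded above and below on $\mathcal B$, so it affects Theorem~\ref{thm:KM} only through constants.

We claim that there is $\rho>0$, independent of $t$, such that for all $R\geq R_0(t)$ and every integral $k$-vector $w$,
\begin{equation}\label{claim}
\sup_{\alpha\in\mathcal B}|\Phi_{t,R}(\alpha)w|\geq\rho .
\end{equation}
Any $w\in\bigwedge^kH$ decomposes as
$$w=w_0+e_\alpha\wedge w_1+\kappa\wedge w_2+\kappa\wedge e_\alpha\wedge w_3,\qquad w_j=w_j(\alpha)\in\textstyle\bigwedge H_\alpha .$$
Reading off the weights of three of these terms, we find
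\begin{equation}\label{weights}
|\Phi_{t,R}(\alpha)w|\geq c\,\big(t^k|w_0|+t^kR\,|w_2|+t^{k-b}|w_3|\big).
\end{equation}
Let $\iota_\alpha$ denote contraction with the functional $A\mapsto A\cdot e_\alpha$. Then
\begin{equation}\label{contract}
e_\alpha\wedge w=e_\alpha\wedge w_0+e_\alpha\wedge\kappa\wedge w_2,\qquad\iota_\alpha w=(e_\alpha\cdot\kappa)\,(w_2+e_\alpha\wedge w_3).
\end{equation}
Suppose that $w_0$, $w_2$ and $w_3$ vanish throughout $\mathcal B$. For all $\alpha,\alpha'\in\mathcal B$ we then have
$$(e_\alpha\cdot e_{\alpha'})\,w=\iota_\alpha(e_{\alpha'}\wedge w)+e_{\alpha'}\wedge\iota_\alpha w=0 .$$
The polynomial $e_\alpha\cdot e_{\alpha'}$ is not identically zero, so $w=0$. The left side of the following inequality is therefore a norm, and
\begin{equation}\label{norm}
\sup_{\alpha\in\mathcal B}\big(|w_0|+|w_2|+|w_3|\big)\geq c\,|w|.
\end{equation}

Now let $w$ be an integral $k$-vector, so that $|w|\geq1$, and let $W\subset H$ be the subspace it represents. If $W$ contains every $e_\alpha$, then $w_0=w_2=0$ by \eqref{contract}. Since $t^{k-b}\geq1$, inequalities \eqref{weights} and \eqref{norm} give \eqref{claim}, with a constant $\rho$ independent of $t$, $R$ and $w$. We fix this $\rho$.

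For the remaining $w$, the same inequalities bound the supremum below by $c\,t^b|w|$. For a given $t$, this leaves finitely many $w$ to consider. For each of them, $\{\alpha:e_\alpha\in W\}$ is a proper real algebraic subset of $V$. So is $\{\alpha:\iota_\alpha w=0\}$, by \eqref{sep}. Choose $\alpha\in\mathcal B$ outside both. Then $\iota_\alpha w$ is a non-zero element of $\bigwedge^{k-1}W$ and $e_\alpha\notin W$, so $e_\alpha\wedge\iota_\alpha w\neq0$. By \eqref{contract}, this means that $w_2\neq0$, and the right side of \eqref{weights} tends to infinity with $R$. This proves the claim.

If $A$ satisfies \eqref{box}, its three components have sizes at most $CKR^{7/8}$, $CK$ and $CK/R$. Therefore
$$|\Phi_{t,R}(\alpha)A|\leq CK\big(t^{1-b}R^{-1/8}+t\big).$$
For each fixed $t$, Theorem~\ref{thm:KM} gives $\limsup_{R\to\infty}|\mathcal E_R(K)|\leq C(Kt)^\vartheta$. We conclude by letting $t\to0$.
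\end{proof}

\subsection*{Systolic freedom for irregularity at least three}
We now prove Theorem~\ref{thmA}~b) in a stronger form: the normalized systole of the metrics \eqref{metrics} tends to infinity in measure.

\begin{teo}\label{thm:measure}
Let $X$ be separated by one-forms, with $q\geq3$. For every $L>0$,
$$\lim_{R\to\infty}\big|\{\alpha\in\mathcal B:\ \Sys(g_{\alpha,R})<L\,\Vol(g_{\alpha,R})^{1/2}\}\big|=0 .$$
\end{teo}
\begin{proof}
Since $\omega_\alpha^2=0$, we have $\Vol(g_{\alpha,R})=\Vol(h)+R^2\,e_\alpha\cdot[\omega_h]$. Hence there is $K\geq1$, depending only on $L$ and $\mathcal B$, such that each $\alpha$ in the displayed set admits a homologically non-trivial integral cycle $T$ of $g_{\alpha,R}$-area at most $KR$.

We have $g_{\alpha,R}\geq h$, and the forms $\mathrm{Re}\,\alpha$ and $\mathrm{Im}\,\alpha$ have $g_{\alpha,R}$-norm at most $1/R$. Also $\omega_\alpha=\mathrm{Re}\,\alpha\wedge\mathrm{Im}\,\alpha$. It follows that
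$$\M(T)\leq KR,\qquad\N_\alpha(T)\leq2K,\qquad|[T]\cdot e_\alpha|\leq K/R.$$

Let $\mathcal G_j$ be the set of $\alpha\in\mathcal B$ for which the conclusion of Theorem~\ref{thm:estimate} holds with $C=j$. These sets are closed in $\mathcal B$ and increase with $j$. By Lemma~\ref{lem:generic} and Theorem~\ref{thm:estimate}, their union has full measure. If our $\alpha$ lies in $\mathcal G_j$, then $A=[T]$ satisfies \eqref{box} with $6jK^2$ in place of $K$. The displayed set is therefore contained in
$$(\mathcal B\setminus\mathcal G_j)\cup\mathcal E_R(6jK^2).$$
We let $R\to\infty$, apply Proposition~\ref{prop:lattice}, and then let $j\to\infty$.
\end{proof}

Rescaling to volume one gives Theorem~\ref{thmA}~b).

\subsection*{The isosystolic inequality for irregularity two}
Suppose that $X$ is separated by one-forms and $q=2$. The Albanese map is then finite and surjective, so it is injective on real cohomology. By \eqref{sep}, it is also injective on $H_2$. Thus Theorem~\ref{thmA}~a) follows from the next proposition, whose proof is a variant of Loewner's classical argument.

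\begin{prop}\label{prop:torus}
Let $\phi:X\to X_0$ be a finite holomorphic map of degree $k$ from a compact K\"ahler surface onto a complex $2$-torus. Suppose that $\phi$ induces an isomorphism on $H^2(\cdot,\R)$. Then every K\"ahler metric $g$ on $X$ satisfies $\Sys(g)^2\leq Ck\,\Vol(g)$, where $C$ is a universal constant.
\end{prop}
\begin{proof}
Write $[\omega_g]=\phi^*[\omega_0]$, with $\omega_0$ a constant real $(1,1)$-form. For every non-zero holomorphic $1$-form $\zeta$ on $X_0$,
\begin{equation}\label{energy}
0<\|\phi^*\mathrm{Re}\,\zeta\|^2_{L^2(g)}=\int_X\omega_g\wedge\phi^*\omega_\zeta=k\int_{X_0}\omega_0\wedge\omega_\zeta .
\end{equation}
Hence $\omega_0$ is positive. It defines a flat metric of volume $V_0=\Vol(g)/k$. By Minkowski's second theorem, there are linearly independent constant real $1$-forms $\xi_1,\xi_2$ with integral periods and $|\xi_1||\xi_2|\leq CV_0^{-1/2}$.

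Their pull-backs define a smooth map $X\to\R^2/\Z^2$, whose regular fibers are Poincar\'e dual to $\phi^*[\xi_1\wedge\xi_2]\neq0$. By the coarea formula, the Cauchy--Schwarz inequality and \eqref{energy}, the average area of these fibers is
$$\int_X|\phi^*\xi_1\wedge\phi^*\xi_2|_g\,d\Vol_g\leq kV_0\,|\xi_1||\xi_2|\leq C\big(k\,\Vol(g)\big)^{1/2}.$$
This concludes the proof.
\end{proof}

\section{Applications and the Complex Projective Space}\label{sec:app}

In this section we deduce Corollaries~\ref{corB} and~\ref{corC} from the previous results, and then prove Theorem~\ref{thmD}.

\begin{proof}[Proof of Corollary~\ref{corB}]
If one factor is rational, the classes of the two factors generate $H_2$. The volume of a K\"ahler metric is then the product of their areas, so $\Sys^2\leq\Vol$. If both factors are elliptic, we apply Proposition~\ref{prop:torus} to the identity map.

In the remaining cases both genera are positive and $q\geq3$, so it suffices to check \eqref{sep}. Suppose that an integral class $A$ annihilates every $\omega_\alpha$. Taking $\alpha$ pulled back from either factor shows that $A$ lies in the K\"unneth summand $H_1(C_1,\Z)\otimes H_1(C_2,\Z)$. By polarization, $A$ also annihilates $\alpha_1\wedge\bar\alpha_2$ for all holomorphic $1$-forms $\alpha_j$ on $C_j$. These products span the holomorphic $2$-forms of $C_1\times\overline{C_2}$. Thus $A$ is an integral class of type $(1,1)$ in the mixed K\"unneth summand of that surface. Such classes correspond bijectively to homomorphisms $\mathrm{Jac}\,C_1\to\mathrm{Jac}\,\overline{C_2}$, so $A=0$.
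\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
By the previous proof, $X=C\times E$ is separated by one-forms. Choose $\mathcal B$ so that no form in its closure vanishes along the factor $E$. Let $g_C$ be the hyperbolic metric of $C$. The tensor $g_C+R^2|\alpha|^2$ is then a K\"ahler metric. It is locally isometric to $\mathbb H^2\times\R^2$, through the projection to $C$ and a local primitive of $R\alpha$. It is bi-Lipschitz to $g_{\alpha,R}$, uniformly in $\alpha\in\mathcal B$ and $R\geq1$. Item a) now follows from Theorem~\ref{thm:measure}.

For b), let $g$ be a K\"ahler metric on $X$ with systole $s$. Multiply it by the Fubini--Study metric on $\C P^{n-2}$ whose lines have area $s$. A non-trivial $2$-cycle in the product projects non-trivially to one of the factors, so the product has systole $s$. Its volume is $\Vol(g)\,s^{n-2}/(n-2)!$. The ratio $\Sys^n/\Vol$ therefore equals $(n-2)!\,s^2/\Vol(g)$, which is unbounded.
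\end{proof}

For the last proof we stretch the neck along an irrational ellipsoid that almost fills $\C P^n$. In symplectic field theory, this operation forces pseudo-holomorphic curves to approach closed Reeb orbits \cite{EGH}. We show that it acts in the same way on suitable slices of any integral cycles of bounded area. A conformal factor then makes the closed orbits too expensive.

\begin{proof}[Proof of Theorem~\ref{thmD}]
Use the action-angle coordinates $y_j=|z_j|^2/|z|^2$ and $\theta_j=\arg(z_j/z_0)$, for $1\leq j\leq n$. Normalize the Fubini--Study metric $g_0$ so that its K\"ahler form is $\omega=\sum dy_j\wedge d\theta_j$. Lines then have area $2\pi$. On the affine chart $\{\sum y_j<1\}$, the form $\eta=\sum y_j\,d\theta_j$ is a smooth primitive of $\omega$. Unless otherwise indicated, norms and lengths refer to $g_0$.

Fix $L\geq1$. Choose numbers $b_1,\dots,b_n>1$ with pairwise irrational ratios, and put
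$$Q=\sum b_jy_j,\qquad\xi=\sum b_j\,\partial_{\theta_j}.$$
The ellipsoid $\{Q\leq1\}$ lies in the affine chart. Take the $b_j$ so close to one, and $\delta>0$ so small, that the set $\Omega=\{Q\geq1-3\delta\}$ has volume less than $L^{-n}\Vol(g_0)/2$.

On the collar $\{1-3\delta\leq Q\leq1\}$, the field $\xi$ does not vanish. Its periodic orbits there form the compact null set $O$ where only one $y_j$ is non-zero. Their lengths are bounded below by some $\ell_0>0$. Set $C_1=2L\max|\xi|/\delta$, and choose a smooth function $\phi\geq1$ with
$$\phi\geq L\ \text{ on }\Omega,\qquad\phi>C_1/\ell_0\ \text{ on }O,\qquad\int\phi^n\,d\Vol_{g_0}\leq2\,\Vol(g_0).$$

We now define the K\"ahler metrics. Let $\chi\geq0$ be smooth, supported in $(1-3\delta,1)$, and equal to one on $I=[1-2\delta,1-\delta]$. Choose $\psi$ with $\psi''=\chi$. For $s\geq0$, add $s\,\psi(Q)$ to the symplectic potential of $g_0$. The added function is smooth and convex on the closed moment simplex. It multiplies the determinant of the Hessian by the smooth positive function
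$$m_s^2\doteq1+s\,\chi(Q)\,|\xi|^2 .$$
By \cite[Theorem 2.8 and Remark 2.4]{Abreu}, a potential with these properties defines a smooth K\"ahler metric $g_s$ with K\"ahler form $\omega$, whose complex structure is biholomorphic to the standard one.

The metric is given by the Hessian of the potential in the $y$-variables, and by the inverse of the Hessian in the $\theta$-variables. Inverting a rank-one perturbation, we find
$$g_s=g_0+s\chi(Q)\,dQ^2-s\chi(Q)\,m_s^{-2}\,g_0(\xi,\cdot)^2 .$$
Thus $g_s$ multiplies lengths by $m_s$ along $\nabla Q$, divides them by $m_s$ along $\xi$, and agrees with $g_0$ on the orthogonal complement. In particular, $|dQ|_{g_s}=|\xi|/m_s$. The volume form is unchanged, so $\Vol(\phi g_s)\leq2\Vol(g_0)$. It remains to prove that $\Sys(\phi g_s)\geq L$ for large $s$.

Suppose not. Along a sequence $s\to\infty$, there are homologically non-trivial integral cycles $T_s$ of $\phi g_s$-area at most $L$. By the coarea inequality for $g_s$, there are $t_s\in I$ such that the slices $c_s=\partial(T_s\res\{Q<t_s\})$ are integral $1$-cycles satisfying
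\begin{equation}\label{neck}
\int\phi\,\big(|\mathbf t^\parallel|^2+m_s^2\,|\mathbf t^\perp|^2\big)^{1/2}\,d\|c_s\|\leq C_1 .
\end{equation}
Here $\mathbf t^\parallel$ and $\mathbf t^\perp$ are the components of the $g_0$-unit tangent of $c_s$ parallel and orthogonal to $\xi$.

By the Federer--Fleming compactness theorem, a subsequence of $c_s$ converges weakly to an integral $1$-cycle $c$ in the collar, with $\int\phi\,d\|c\|\leq C_1$. Since $m_s\to\infty$ uniformly on $Q^{-1}(I)$, estimate \eqref{neck} shows that $c$ annihilates every $1$-form that vanishes on $\xi$. Hence $c$ is tangent to $\xi$ almost everywhere.

An integral $1$-cycle is a sum, without cancellation, of simple closed Lipschitz curves \cite[4.2.25]{Federer}. Those composing $c$ are tangent to $\xi$, so they are periodic orbits. Each would contribute more than $C_1$ to $\int\phi\,d\|c\|$. Therefore $c=0$, and
$$\big(T_s\res\{Q<t_s\}\big)(\omega)=c_s(\eta)\longrightarrow0 .$$
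Since $|T_s(\omega)|\geq2\pi$, the integral of $\omega$ over the part of $T_s$ in $\{Q\geq t_s\}$ has absolute value at least $2\pi-o(1)$. This part lies in $\Omega$, where $\phi\geq L$. By Wirtinger's inequality for $g_s$, its $\phi g_s$-area is at least $L(2\pi-o(1))$. This contradicts the choice of $T_s$.
\end{proof}

\end{document}
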